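\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Var}{Var}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Sharp volume growth of steady gradient Ricci solitons\\ without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the volume of balls in an arbitrary complete steady gradient Ricci soliton from both sides in terms of the Nash entropy. In particular, every such soliton has at most Euclidean volume growth. When the entropy is bounded, we recover the growth rates $r^{\frac{n+1}{2}}$ and $r^n$ of Bamler, Chan, Ma and Zhang with no curvature assumption, and we find the best asymptotic constant in both estimates. In dimension at most four, the entropy bound is equivalent to $\kappa$-noncollapsing. In every higher dimension it is not.
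\end{abstract}

\section{Introduction}

Gradient Ricci solitons are self-similar solutions of the Ricci flow, and they appear as models for its singularities. For shrinking solitons the range of volume growth is known with no curvature assumption: on a complete noncompact shrinker it is at least linear \cite{MW12} and at most Euclidean \cite{CZ10}. Much less is known for steady solitons, which include the Bryant soliton and the examples of Appleton \cite{Ap17} and Lai \cite{Lai20}.

A steady gradient Ricci soliton is a triple $(M^n,g,f)$ with $\Ric=\nabla^2f$. We always take $M$ complete and connected, with $n\ge2$. Then $R\ge0$ by \cite{Ch09}, and $R+|\nabla f|^2$ is constant. Unless $g$ is Ricci-flat and $f$ is constant, we can rescale so that
\begin{equation}\label{norm}
\Ric=\nabla^2f,\qquad R+|\nabla f|^2=1 .
\end{equation}
If $\Phi_t$ is the flow of $-\nabla f$, then $g_t=\Phi_t^*g$ is a Ricci flow, called the canonical form. We write $\N_x(t)$ for its pointed Nash entropy at $(x,0)$ and scale $t$. We shall see in \S\ref{s:heat} that this is always well defined, nonpositive and nonincreasing in $t$, and that
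\[
\mu_\infty:=\lim_{t\to\infty}\N_x(t)\in[-\infty,0]
\]
does not depend on $x$.

Munteanu and \v{S}e\v{s}um \cite{MS13} proved that $cr\le|B_r(o)|\le Ce^{a\sqrt r}$ for large $r$, and remarked that they knew no example of superpolynomial growth. As far as we know, this has remained the best general upper bound. Wei and Wu \cite{WW13} obtained Euclidean growth under a condition on $f$; see also the survey \cite{CMZ22}. The closest result to ours is due to Bamler, Chan, Ma and Zhang \cite{BCMZ}, who improved an estimate from \cite{CMZ21b}. They assume that $\mu_\infty>-\infty$ and that the soliton has bounded curvature or is a singularity model. They conclude that
\[
\frac{c(n)e^{\mu_\infty}}{\sqrt{1-\mu_\infty}}\,r^{\frac{n+1}2}\le|B_r(o)|\le Cr^n\qquad\text{for }r>\bar r(n,\mu_\infty).
\]
They also ask whether the entropy bound is equivalent to weak or to strong noncollapsing. Finer volume estimates have recently been obtained under positivity or symmetry assumptions \cite{HS26,DW26,Xi26}.

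Our main theorem has no hypothesis beyond completeness. Here $\omega_n$ is the volume of the unit ball in $\R^n$.

\begin{Theorem}\label{main}
Let $(M^n,g,f)$ be a complete steady gradient Ricci soliton normalized by \eqref{norm}, and let $o\in M$. For every $r>0$,
\begin{equation}\label{twosided}
\Big(1-\frac{C(n)}{\sqrt r}\Big)\int_0^r(4\pi et)^{\frac{n-1}2}e^{\N_o(t)}\,dt\ \le\ |B_r(o)|\ \le\ C(n)\,e^{\N_o(r^2)}r^n .
\end{equation}
Moreover, $|B_r(o)|\ge c(n)e^{\mu_\infty}\min\{r^n,r^{\frac{n+1}2}\}$ for every $r>0$, and
\begin{equation}\label{sharp}
\liminf_{r\to\infty}\frac{|B_r(o)|}{r^{\frac{n+1}2}}\ge\frac{2\,(4\pi e)^{\frac{n-1}2}}{n+1}\,e^{\mu_\infty},
\qquad
\limsup_{r\to\infty}\frac{|B_r(o)|}{r^n}\le\omega_n\,e^{\mu_\infty}.
\end{equation}
The first inequality in \eqref{sharp} is an equality on the Bryant soliton $(n\ge3)$. The second is an equality on $N\times\R$ whenever $N$ is Ricci-flat with Euclidean volume growth.
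\end{Theorem}

\begin{Corollary}\label{cor}
On every complete steady gradient Ricci soliton, $|B_r(x)|\le(2\pi e^2/n)^{n/2}\,r^n$ for all $x$ and all $r>0$.
\end{Corollary}

We call the soliton \emph{$\kappa$-noncollapsed} if $|B_{g_t}(x,r)|_{g_t}\ge\kappa r^n$ whenever $|\Rm|\le r^{-2}$ on $B_{g_t}(x,r)\times[t-r^2,t]$. This is Perelman's weak notion. For steady solitons it was known to be equivalent to $\mu_\infty>-\infty$ when $\Ric\ge0$ and $|\Rm|\le CR$ \cite{MZ21}. We determine the dimensions in which the equivalence holds in general.

\begin{Theorem}\label{four}
\begin{enumerate}[(1)]
\item Let $n\le4$. A complete steady gradient Ricci soliton satisfying \eqref{norm} has $\mu_\infty>-\infty$ if and only if it is $\kappa$-noncollapsed for some $\kappa>0$. In that case $\mu_\infty\ge-Y(\kappa)$, and hence $|B_r(o)|\ge c(\kappa)r^{\frac{n+1}2}$ for all $r\ge1$.
\item For every $n\ge5$ there is a $\kappa$-noncollapsed soliton satisfying \eqref{norm} with linear volume growth and $\mu_\infty=-\infty$. If $n\ge6$, it can be chosen not Ricci-flat.
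\end{enumerate}
\end{Theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item The factor $e^{\N_o(r^2)}$ in \eqref{twosided} cannot be replaced by $e^{\mu_\infty}$ at all radii. Small balls are almost Euclidean, while $e^{\mu_\infty}=1/k$ on the product of $\R$ with an ALE space of type $A_{k-1}$.
\item We also show that $\mu_\infty$ always equals Perelman's $\nu$-entropy of $(M,g)$. Thus \eqref{sharp} can be stated without reference to the flow. The corresponding logarithmic Sobolev inequality was proved in \cite{CMZ21b} under curvature bounds.
\item Three questions remain open here. We do not know whether strong noncollapsing, in which only $R\le r^{-2}$ is assumed on the ball, implies $\mu_\infty>-\infty$ when $n\ge5$. We do not know whether the constant in Corollary \ref{cor} can be lowered to $\omega_n$. We also do not classify the cases of equality in \eqref{sharp}.
\end{enumerate}

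\section{Proofs}

The conjugate heat kernel at scale $t$ occupies a volume of about $(4\pi et)^{n/2}e^{\N_o(t)}$, and it concentrates in the slab $|f-f(o)-t|\lesssim\sqrt t$. Summing over these slabs gives the lower bound. The picture is the one behind the ball packing in \cite{BCMZ}, but we carry out the sum by an exact Gaussian identity, so that no constant is lost. For the sharp upper bound, we show that at large scales the distribution function of the heat kernel obeys the volume equation of a shrinker.

No curvature bound is needed, because on the static manifold the heat operator has vanishing Bakry--\'Emery curvature. Heat kernel estimates without curvature bounds were developed for shrinkers in \cite{LW20,WW26}. Several estimates in \S\ref{s:heat} are steady counterparts of results in \cite{Per02,HN14,Bam20a}.

\subsection{The heat kernel on the static background}\label{s:heat}

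Let $L=\Delta+\langle\nabla f,\nabla\,\cdot\,\rangle$, which is symmetric with respect to $dm=e^fdg$. By \eqref{norm} and Bochner's formula,
\begin{equation}\label{basic}
Lf=1,\qquad Le^{-f}=-Re^{-f},\qquad \tfrac12L|\nabla v|^2=|\nabla^2v|^2+\langle\nabla v,\nabla Lv\rangle .
\end{equation}
Let $P_t=e^{tL}$, with minimal kernel $p_t$ relative to $m$, and set
\[
K_t(x,y)=p_t(x,y)e^{f(y)},\qquad d\nu_{x,t}=K_t(x,\cdot)\,dg .
\]
Composition with $\Phi_t$ turns solutions of $\partial_tv=Lv$ into solutions of the heat equation of $g_t$. So $K_t(x,\Phi_{-t}(\cdot))$ is the conjugate heat kernel based at $(x,0)$, at time $-t$. The Nash entropy is therefore
\[
\N_x(t)=H_x(t)-\tfrac n2\log(4\pi et),\qquad H_x(t)=-\int\log K_t(x,\cdot)\,d\nu_{x,t}.
\]
Since $e^{-f}$ is a positive supersolution,
\begin{equation}\label{mass}
\int K_t(x,y)\,dg(x)=e^{f(y)}P_te^{-f}(y)\le1 .
\end{equation}

By \eqref{basic}, $L$ satisfies the condition $CD(0,\infty)$. We use the following standard consequences \cite[Chapters 3--5]{BGL}. Each $\nu_{x,t}$ is a probability measure, and
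\begin{gather}
|\nabla P_t\phi|\le P_t|\nabla\phi|,\qquad \Var_{\nu_{x,t}}\phi\le2tP_t|\nabla\phi|^2(x),\label{grad}\\
t\frac{|\nabla P_t\phi|^2}{P_t\phi}\le P_t(\phi\log\phi)-P_t\phi\log P_t\phi\le tP_t\frac{|\nabla\phi|^2}{\phi}\qquad(\phi\ge0),\label{lsi}\\
\nu_{x,t}\{\phi\ge P_t\phi(x)+s\}\le e^{-s^2/4t}\qquad(|\nabla\phi|\le1,\ s\ge0),\label{conc}\\
\int\Big(\frac{K_t(x,\cdot)}{K_t(x',\cdot)}\Big)^{\theta}d\nu_{x,t}\le\exp\frac{\theta(1+\theta)\,d^2(x,x')}{4t}\qquad(\theta>0).\label{wang}
\end{gather}
The last inequality is the dual form of F.-Y.~Wang's Harnack inequality \cite{Wa97}.

As $|\nabla f|\le1$, the operator $L$ also satisfies $CD(-1,n+1)$. Hence volumes grow at most exponentially, and $p_t$ has two-sided Gaussian bounds on bounded time intervals \cite[Theorem 1.2]{JLZ16}. Let $\lambda$ be a compactly supported probability measure, let $q_t=\int p_t(x,\cdot)\,d\lambda(x)$, and let $d=d(o,\cdot)$. Locally uniformly in $t>0$, we then have
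\begin{equation}\label{gauss}
C^{-1}e^{-Cd^2}\le q_t\le Ce^{-d^2/C},\qquad|\nabla\log q_t|\le C(1+d).
\end{equation}
The gradient bound follows from the left half of \eqref{lsi}, applied to $q_{t/2}$. The constants in \eqref{gauss} depend on the soliton. We use them only to remove cutoff functions, and in particular to apply \eqref{grad} to functions of polynomial growth.

\begin{Lemma}\label{moments}
We have $\int d^2\,d\nu_{o,t}\le(t+\sqrt{2nt})^2$ and $\int(f-f(o)-t)^2\,d\nu_{o,t}\le2t$. Also $P_tf=f+t$.
\end{Lemma}

\begin{proof}
Along a minimizing unit speed geodesic from $o$, the radial Ricci curvature is $f''$. The second variation formula gives
\[
\Delta d\le\frac{n-1}d-\frac1{d^2}\int_0^ds^2f''\,ds=\frac{n-1}d-f'(d)+\frac2{d^2}\int_0^dsf'\,ds .
\]
Thus $Ld\le\frac{n-1}d+1$, and $Ld^2\le2n+2d$ in the sense of distributions. It follows that $y(t)=\int\min\{d^2,k\}\,d\nu_{o,t}$ satisfies $y(t)\le\int_0^t(2n+2\sqrt y)$. The function $(t+\sqrt{2nt})^2$ is a supersolution of $y'=2n+2\sqrt y$, so letting $k\to\infty$ proves the first claim. The identity $P_tf=f+t$ follows from $Lf=1$. The remaining claim then follows from \eqref{grad}.
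\end{proof}

\begin{Lemma}\label{entropy}
With $q_t$ as above, put $v=\log q_t$, $u=q_te^f$, $d\nu=u\,dg$, and
\[
H(t)=-\int\log u\,d\nu,\qquad\F(t)=\int(|\nabla\log u|^2+R)\,d\nu .
\]
These functions are locally absolutely continuous. For almost every $t$,
\[
H'=\F=-\int\Delta v\,d\nu,\qquad\F'=-2\int|\nabla^2v|^2\,d\nu\le-\tfrac2n\F^2 .
\]
In particular, $0\le\F(t)\le\frac n{2t}$.
\end{Lemma}

\begin{proof}
Let $I=\int|\nabla v|^2d\nu$. From $Lf=1$ we get $\int\langle\nabla v,\nabla f\rangle\,d\nu=-1$ and $\frac d{dt}\int f\,d\nu=1$. Hence $\F=I-1$ by \eqref{norm}. By \eqref{basic},
\[
(\partial_t-L)(qv)=-q|\nabla v|^2,\qquad(\partial_t-L)(q|\nabla v|^2)=-2q|\nabla^2v|^2 .
\]
Integrate these against $\eta^2\,dm\,dt$, where the cutoffs $\eta$ exhaust $M$ and $|\nabla\eta|\le1$. The error in the second identity is at most
\[
\epsilon\iint\eta^2q|\nabla^2v|^2+C_\epsilon\iint_{\{\nabla\eta\ne0\}}q(1+|\nabla v|^3).
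\]
The last integral tends to zero by \eqref{gauss}, and so does the error in the first identity. We obtain $H'=I-1$ and $I'=-2\int|\nabla^2v|^2d\nu$. Finally, $\int\Delta v\,d\nu=\int Lv\,d\nu+1=1-I$. The inequalities follow from Cauchy--Schwarz and an integration.
\end{proof}

Take $\lambda=\delta_x$. Then $H_x$ is nondecreasing and $\N_x$ is nonincreasing. By \eqref{grad},
\begin{equation}\label{var}
\Var_{\nu_{x,t}}\big(\log K_t(x,\cdot)\big)\le n .
\end{equation}
Jensen's inequality and Lemma \ref{moments} give, as $t\to0$,
\[
H_o(t)\le\log\int e^{-d^2/4t}dg+\frac1{4t}\int d^2\,d\nu_{o,t}\le\tfrac n2\log(4\pi et)+o(1).
\]
Hence $\N_o\le0$. Writing $K_t(x,\cdot)=(4\pi t)^{-n/2}e^{-\phi}$, we also recover Perelman's formula:
\begin{equation}\label{W}
\W_x:=(t\N_x)'=\N_x+t\F-\tfrac n2\le\N_x,\qquad
\W_x'=-2t\int\Big|\Ric+\nabla^2\phi-\frac g{2t}\Big|^2d\nu_{x,t}.
\end{equation}
Since $\N_x$ is the time average of the monotone function $\W_x$, the two have the same limit as $t\to\infty$.

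The first assertion of the next lemma corresponds to Bamler's gradient estimate \cite{Bam20a}. It shows that $\mu_\infty$ is independent of the base point. The second is needed only for Theorem \ref{four}.

\begin{Lemma}\label{basepoint}
The function $x\mapsto\N_x(t)$ is $\sqrt{n/2t}$-Lipschitz. For almost every $s$,
\[
\Big|\frac d{ds}\N_{\Phi_s(x)}(t)\Big|\le\sqrt{\frac{n\,R(\Phi_s(x))}{2t}} .
\]
\end{Lemma}

\begin{proof}
The function $x\mapsto H_x(t)$ is continuous by \eqref{gauss}. Fix $x$ and let $\psi=-\log K_t(x,\cdot)$. By Jensen's inequality, $H_{x'}(t)\le P_t\psi(x')$, with equality at $x'=x$. So it is enough to bound the derivatives of the upper barrier $P_t\psi$ at $x$.

First, $|\nabla P_t\psi|^2\le\F\le\frac n{2t}$ by \eqref{grad}. Next, integration by parts and $\Delta f=R$ give $P_t\langle\nabla f,\nabla\psi\rangle=P_tR$ at $x$. Apply \eqref{grad} to $f+a\psi$ with $a\in\R$, and use $P_tf=f+t$. At $x$ this yields
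\[
1-R+2a\langle\nabla f,\nabla P_t\psi\rangle\le1+(2a-1)P_tR+a^2P_t|\nabla\psi|^2\le1+a^2\F .
\]
Since $a$ is arbitrary, $\langle\nabla f,\nabla P_t\psi\rangle^2\le R(x)\F$.
\end{proof}

The next proof uses the concavity of entropy power; compare \cite{Vi00}.

\begin{Lemma}\label{logsob}
If $w\in C_c^\infty(M)$, $\int w^2dg=1$ and $\tau>0$, then
\[
\int\big(\tau(4|\nabla w|^2+Rw^2)-w^2\log w^2\big)\,dg-n-\tfrac n2\log(4\pi\tau)\ge\mu_\infty .
\]
The infimum of the left side over all $w$ and $\tau$ equals $\mu_\infty$.
\end{Lemma}

\begin{proof}
Assume $\mu_\infty>-\infty$, and apply Lemma \ref{entropy} with $d\lambda=w^2dg$. It shows that $e^{2H/n}$ is concave. Since entropy is concave under mixtures,
\[
H(t)\ge\int H_x(t)\,d\lambda(x)\ge\mu_\infty+\tfrac n2\log(4\pi et).
\]
A concave function lying above a line through the origin for all $t>0$ has at least the slope of that line. Hence
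\begin{equation}\label{stam}
\F e^{2H/n}\ge2\pi ne\,e^{2\mu_\infty/n}\qquad\text{for all }t>0 .
\end{equation}
Put $\F(0)=\int(4|\nabla w|^2+Rw^2)\,dg$ and $H(0)=-\int w^2\log w^2\,dg$. For $q_0=w^2e^{-f}$ we have $\int|\nabla q_0|^2q_0^{-1}dm=\F(0)+1$. By \eqref{grad}, $|\nabla q_t|^2/q_t\le P_t(|\nabla q_0|^2/q_0)$. Integrating this inequality and \eqref{lsi} against $m$ gives $\F(t)\le\F(0)$ and $H(t)\le H(0)+t\F(0)$. So \eqref{stam} holds at $t=0$. The stated inequality follows, because $\tau\F-\frac n2\log\F\ge\frac n2-\frac n2\log\frac n{2\tau}$.

For the last claim, whether or not $\mu_\infty$ is finite, take $\tau=t$ and cutoffs of $w=\sqrt{K_t(o,\cdot)}$. The left side then approximates $\W_o(t)$, which tends to $\mu_\infty$.
\end{proof}

\subsection{Volume estimates at a fixed scale}

\begin{Lemma}\label{upper}
For all $r,t>0$, we have $|B_r(o)|\le e^{r^2/4t}(4\pi et)^{n/2}e^{\N_o(t)}$.
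\end{Lemma}

\begin{proof}
Apply Jensen's inequality to \eqref{wang} and let $\theta\to0$. This gives
\[
\int\log K_t(x,\cdot)\,d\nu_{o,t}\ge-H_o(t)-\frac{d^2(o,x)}{4t}.
\]
By Jensen's inequality again, $\int K_t(x,\cdot)\,d\nu_{o,t}\ge e^{-H_o(t)-r^2/4t}$ for $x\in B_r(o)$. Integrate over $x\in B_r(o)$ and use \eqref{mass}.
\end{proof}

\begin{Lemma}\label{jensen}
Let $\epsilon=\nu_{o,t}(M\setminus B_r(o))\le\frac12$, and let $\psi\ge0$. Then
\[
\int_{B_r(o)}e^{-\psi}dg\ge(1-\epsilon)\exp\Big(H_o(t)-\sqrt{2n\epsilon}-\frac1{1-\epsilon}\int\psi\,d\nu_{o,t}\Big).
\]
\end{Lemma}

\begin{proof}
Write $K=K_t(o,\cdot)$, and let $\bar\nu$ be $\nu_{o,t}$ conditioned on $B_r(o)$. The left side equals $(1-\epsilon)\int e^{-\psi-\log K}d\bar\nu$. By \eqref{var} and Cauchy--Schwarz, the $\bar\nu$-mean of $-\log K$ differs from $H_o(t)$ by at most $\sqrt{n\epsilon/(1-\epsilon)}$. Now apply Jensen's inequality.
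\end{proof}

\begin{Proposition}\label{lower}
The lower bound in \eqref{twosided} holds.
\end{Proposition}

\begin{proof}
Normalize $f(o)=0$, and set
\[
A(t)=\frac{e^{H_o(t)}}{\sqrt{4\pi et}}=(4\pi et)^{\frac{n-1}2}e^{\N_o(t)},\qquad\epsilon(t)=\nu_{o,t}(M\setminus B_r(o)).
\]
The function $\psi=(f-t)^2/4t$ has mean at most $\frac12$ by Lemma \ref{moments}. So Lemma \ref{jensen} gives
\[
\int_{B_r(o)}\frac{e^{-(f-t)^2/4t}}{\sqrt{4\pi t}}\,dg\ge\big(1-C(n)\sqrt{\epsilon(t)}\big)A(t).
\]
If $\epsilon(t)>\frac12$, this is trivial once $C(n)\ge2$. For every real $s$,
\[
\int_0^\infty\frac{e^{-(s-t)^2/4t}}{\sqrt{4\pi t}}\,dt=e^{(s-|s|)/2}\le1 .
\]
Integrating over $t\in(0,r)$, we therefore obtain
\[
|B_r(o)|\ge\int_0^rA\,dt-C(n)\int_0^r\sqrt\epsilon\,A\,dt .
\]

It remains to bound the last term. By Lemma \ref{moments} and \eqref{conc},
\[
\epsilon(t)\le\exp\Big(-\frac{(r-t-\sqrt{2nr})_+^2}{4r}\Big)\qquad(t\le r).
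\]
Hence $\sqrt{\epsilon(t)}\le C(n)/\sqrt r$ for $t\le r/2$, and $\int_{r/2}^r\sqrt\epsilon\,dt\le C(n)\sqrt r$. The monotonicity of $H_o$ gives $A\le\sqrt2A(r)$ on $[r/2,r]$. The monotonicity of $\N_o$ gives $rA(r)\le\frac{n+1}2\int_0^rA\,dt$. Thus $\int_0^r\sqrt\epsilon\,A\,dt\le C(n)r^{-1/2}\int_0^rA\,dt$.
\end{proof}

\subsection{Level sets of the heat kernel at large scales}

In this subsection $\mu_\infty>-\infty$. Define $h_{x,t}$ by
\[
K_t(x,\cdot)=(4\pi t)^{-n/2}e^{-\mu_\infty-h_{x,t}} .
\]
Bamler \cite{Bam20c} showed that almost constant entropy forces the shrinker identities to hold approximately. We need this only after pushing forward to the real line, where Lemma \ref{logsob} gives a short proof. The resulting equation is that of Cao and Zhou \cite{CZ10}, and the monotone quantity below is that of Chow, Lu and Yang \cite{CLY12}. For the relation between entropy and asymptotic volume ratio on shrinkers, see \cite{WW23}.

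\begin{Lemma}\label{levels}
Suppose that $t_i\to\infty$ and that $h_i=h_{o,t_i}$ satisfies
\begin{equation}\label{goodtimes}
\int\big|t_i(\Ric+\nabla^2h_i)-\tfrac12g\big|^2d\nu_{o,t_i}\to0 .
\end{equation}
Then, for large $a$,
\[
\limsup_{i\to\infty}\frac{|\{h_i\le a\}|}{(4\pi t_i)^{n/2}}\le(1+\delta_n(a))\,\frac{e^{\mu_\infty}a^{n/2}}{\Gamma(\frac n2+1)},
\]
where $\delta_n(a)$ depends only on $n$ and $a$, and $\delta_n(a)\to0$ as $a\to\infty$.
\end{Lemma}

\begin{proof}
We drop the index $i$ from $t$, $h$ and $\nu=\nu_{o,t}$. Let $\psi\in C_c^\infty(\R)$, and evaluate $\psi$ and $\psi'$ at $h$. Take the trace in \eqref{goodtimes}, multiply by $\psi$, and integrate by parts. This gives
\begin{equation}\label{idA}
\int\big[t(\psi-\psi')|\nabla h|^2+\psi\,(tR-\tfrac n2)\big]d\nu\to0 .
\end{equation}

Let $\eta=1+\epsilon\psi$ and $Z=\int\eta^2d\nu$. Lemma \ref{logsob}, applied with $\tau=t$ to cutoffs of $\eta\sqrt{K_t(o,\cdot)/Z}$, says that
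\[
J(\epsilon):=\int\big[t(2\eta'-\eta)^2|\nabla h|^2+(tR+h-n-\log\eta^2)\eta^2\big]d\nu+Z\log Z\ge0 .
\]
Here $J(0)=\W_o(t)-\mu_\infty\to0$. Since $t\F\le\frac n2$, we have $|J''|\le C(n,\psi)$ on an interval around $0$ that does not depend on $i$. Hence $J'(0)\to0$, that is,
\[
\int\big[t(\psi-2\psi')|\nabla h|^2+\psi\,(tR+h-n)\big]d\nu\to0 .
\]
Subtracting this from twice \eqref{idA}, we get
\begin{equation}\label{idB}
\int\psi\,\big(t|\nabla h|^2+tR-h\big)\,d\nu\to0 .
\end{equation}

Let $V_i$, $\alpha_i$ and $S_i$ be the push-forwards under $h$ of the measures
\[
e^hd\nu=(4\pi t)^{-n/2}e^{-\mu_\infty}dg,\qquad t|\nabla h|^2e^hd\nu,\qquad tRe^hd\nu .
\]
Then $\int e^{-s}dV_i=1$ and $\int e^{-s}(d\alpha_i+dS_i)\le\frac n2$. Pass to a subsequence realizing the $\limsup$, along which these measures converge vaguely to $V,\alpha,S$. Write $V(s)$ and $S(s)$ for the measures of $(-\infty,s]$. No mass escapes to $-\infty$, so $\limsup V_i(a)\le V(a)$. It suffices to bound $V(a)$.

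By \eqref{idB}, $d\alpha+dS=s\,dV$. In particular, all three measures are supported in $[0,\infty)$. By \eqref{idA}, the distributional derivative of $\alpha$ is $\frac n2dV-dS$. Hence
\begin{equation}\label{ode}
s\,dV-dS=d\alpha=\big(\tfrac n2V(s)-S(s)\big)\,ds,\qquad0\le S(s)\le\tfrac n2V(s).
\end{equation}
It follows that $Q(s)=s^{-n/2}(V(s)-S(s)/s)$ satisfies
\[
dQ=-s^{-\frac n2-1}\Big(1-\frac{n+2}{2s}\Big)S(s)\,ds .
\]
So $Q$ is nonincreasing on $[\frac n2+1,\infty)$. Therefore $V$ grows polynomially, and
\begin{equation}\label{mono}
V(s)\ge\Big(1-\frac n{2a}\Big)\Big(\frac sa\Big)^{n/2}V(a)\qquad\text{for }\tfrac n2+1\le s\le a .
\end{equation}

Now let $G(\beta)=\int e^{-\beta s}dV=\beta\int_0^\infty e^{-\beta s}V(s)\,ds$. Integrating \eqref{ode} against $\beta e^{-\beta s}$ gives
\[
\beta G'+\tfrac n2G=(1-\beta)\int e^{-\beta s}dS .
\]
Thus $\beta^{n/2}G(\beta)\le G(1)\le1$ for $0<\beta\le1$. Take $\beta=a^{-1/2}$ and use \eqref{mono}:
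\[
\Big(1-\frac n{2a}\Big)\frac{V(a)}{a^{n/2}}\int_{(n/2+1)/\sqrt a}^{\sqrt a}\sigma^{n/2}e^{-\sigma}d\sigma\le1 .
\]
The integral tends to $\Gamma(\frac n2+1)$ as $a\to\infty$.
\end{proof}

\begin{Lemma}\label{balls}
Let $0<\theta<1$ and $b\ge b_0(n,\theta,\mu_\infty)$. If $r^2\le4bt$, then
\[
(1-\theta)|B_r(o)|\le|\{h_{o,t}\le(1+3\theta)b\}| .
\]
\end{Lemma}

\begin{proof}
For $x\in B_r(o)$, write $h_{o,t}=h_{x,t}+\log\big(K_t(x,\cdot)/K_t(o,\cdot)\big)$. By \eqref{wang}, the second term exceeds $(1+2\theta)b$ with $\nu_{x,t}$-probability at most $e^{-\theta^2b}$. The first term has mean $\N_x(t)+\frac n2-\mu_\infty\le\frac n2-\mu_\infty$, and its variance is at most $n$. So for large $b$,
\[
\nu_{x,t}\{h_{o,t}\le(1+3\theta)b\}\ge1-\theta .
\]
Integrate over $x\in B_r(o)$ and use \eqref{mass}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
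Proposition \ref{lower} and Lemma \ref{upper} with $t=r^2$ give \eqref{twosided}. Lemma \ref{upper} with $t=r^2/2n$ gives Corollary \ref{cor} for normalized solitons. That estimate is scale invariant, and in the Ricci-flat case it follows from Bishop's theorem.

Since $\N_o\ge\mu_\infty$, \eqref{twosided} implies the first inequality in \eqref{sharp}. It also implies $|B_r(o)|\ge c(n)e^{\mu_\infty}r^{\frac{n+1}2}$ for $r\ge r_0(n)$. If $r\le r_0(n)$, take $t=c(n)r^2$ so small that Lemma \ref{moments} gives $\nu_{o,t}(B_r(o))\ge\frac12$. Then Lemma \ref{jensen} with $\psi=0$ yields $|B_r(o)|\ge c(n)e^{\mu_\infty}r^n$.

If $\mu_\infty=-\infty$, the second inequality in \eqref{sharp} follows from \eqref{twosided}. Otherwise, let $r_i\to\infty$, and fix $\theta$ and $b$ as in Lemma \ref{balls}. Since $\W_o$ has a finite limit, \eqref{W} provides times
\[
t_i\in\big[r_i^2/4b,\ (1+\theta)r_i^2/4b\big]
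\]
that satisfy \eqref{goodtimes}. With $a=(1+3\theta)b$, Lemmas \ref{levels} and \ref{balls} give
\[
\limsup_{i\to\infty}\frac{|B_{r_i}(o)|}{r_i^n}\le\frac{1+\delta_n(a)}{1-\theta}\big((1+\theta)(1+3\theta)\big)^{n/2}\frac{\pi^{n/2}}{\Gamma(\frac n2+1)}\,e^{\mu_\infty}.
\]
Let $b\to\infty$ and then $\theta\to0$.

It remains to check the equality cases. The normalized Bryant soliton has the form $ds^2+\varphi(s)^2g_{S^{n-1}}$ with $\varphi^2\sim2(n-2)s$. So
\[
|B_r(o)|\sim\tfrac2{n+1}(2(n-2))^{\frac{n-1}2}|S^{n-1}|\,r^{\frac{n+1}2}.
\]
Its Nash entropy converges to the entropy of its asymptotic shrinker \cite{MZ21}, the round cylinder. Thus $e^{\mu_\infty}=\big(\frac{2(n-2)}{4\pi e}\big)^{\frac{n-1}2}|S^{n-1}|$, and equality holds. On $N\times\R$, with $f$ the coordinate on $\R$, Ni \cite{Ni04} showed that $e^{\mu_\infty}=\lim_{r\to\infty}|B_r(o)|/\omega_nr^n$.
\end{proof}

\subsection{The curvature scale}

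We now work with parabolic rescalings of canonical forms. For the canonical form itself, the Nash entropy based at $(x,t)$ is $\N_{x,t}(\tau)=\N_{\Phi_t(x)}(\tau)$. Lemma \ref{basepoint} takes the scale invariant form
\begin{equation}\label{lip}
|\nabla\N_{x,t}(\tau)|\le\sqrt{n/2\tau},\qquad|\partial_t\N_{x,t}(\tau)|\le\sqrt{nR(x,t)/2\tau}.
\end{equation}
Define
\[
\rho(x,t)=\sup\{r:|\Rm|\le r^{-2}\text{ on }B_{g_t}(x,r)\times[t-r^2,t]\},\qquad\rho(x)=\rho(x,0).
\]
If the soliton is not flat, $\rho$ is finite, positive and $1$-Lipschitz in $x$. Part (1) below is the $\epsilon$-regularity theorem of \cite{HN14,Bam20a}, which we reprove because the curvature may be unbounded. Part (3) is a quantitative analogue of Bamler's result that Ricci-flat limits are static \cite{Bam20c}.

\begin{Lemma}\label{reg}
There are $\epsilon,\theta,\delta\in(0,1)$, depending only on $n$ and $\kappa$, such that the following hold on every $\kappa$-noncollapsed soliton.
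\begin{enumerate}[(1)]
\item If $\N_{x,t}(r^2)\ge-2\epsilon$, then $|\Rm|\le(\theta r)^{-2}$ on $B_{g_t}(x,\theta r)\times[t-\theta^2r^2,t+\theta^2r^2]$.
\item If $\rho(x,t)\ge r$, then $\N_{x,t}(\theta^2r^2)\ge-\epsilon$.
\item If $\rho(x,t_1)\ge r$ and $\big|\int_{t_1}^{t_2}\sqrt{R(x,t)}\,dt\big|\le\delta r$, then $\rho(x,t_2)\ge\delta r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Rescale so that $r=1$. We claim that, for small $\epsilon$, the bound $\N_{x,t}(1)\ge-4\epsilon$ implies $|\Rm|(x,t)\le1/\epsilon$. Granting this, the first inequality in \eqref{lip} gives $\N(1)\ge-3\epsilon$ on a ball of definite size. The second then keeps $\N(1)\ge-4\epsilon$ there for a definite time in both directions. This proves (1).

If the claim fails, there are flows with $\N_{x_i,0}(1)\to0$ and $|\Rm|(x_i,0)=A_i^4\to\infty$. Start at $(y,t)=(x_i,0)$, and put $Q=|\Rm|(y,t)$. Suppose that $|\Rm|>4Q$ at some point $(y',t'')$ of $B_{g_t}(y,A_iQ^{-1/2})\times[t-Q^{-1},t]$. Then replace $(y,t)$ by $(y',t')$, where $t'\le t$ is the latest time with $|\Rm|(y',t')\ge4Q$. By \eqref{lip}, this changes $\N(1)$ by at most $C(n)A_iQ^{-1/2}$. The displacements are summable, so the procedure stays in a compact set and terminates. The total change in $\N(1)$ is $O(A_i^{-1})$.

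Rescale by the final $Q$ and shift time. We obtain points $y_i$ with
\[
|\Rm|(y_i,0)=1,\qquad|\Rm|\le4\text{ on }B_{g_0}(y_i,A_i)\times[-1,0],\qquad\N_{y_i,0}(1)\to0 .
\]
By noncollapsing and Hamilton's compactness theorem, a subsequence converges to a complete nonflat flow on $(-1,0]$ with bounded curvature. The conjugate heat kernels have mass one and dominate the Dirichlet kernels of fixed domains. So they subconverge smoothly to a positive function $(4\pi|t|)^{-n/2}e^{-\phi}$. Since $\W$ is nonpositive and nonincreasing, $0\ge\W(\frac12)\ge2\N(1)\to0$. By \eqref{W}, the limit satisfies $\Ric+\nabla^2\phi=g/2|t|$ on $(-\frac12,0)$. It is therefore self-similar, and $|t|\sup|\Rm|$ is constant. Bounded curvature forces it to be flat, a contradiction.

(2) It suffices to show that $\rho(x_i,0)\to\infty$ implies $\N_{x_i,0}(1)\to0$. By noncollapsing, the flows converge to static Euclidean space. As above, any limit of the conjugate heat kernels dominates the Gaussian and has mass at most one, so it is the Gaussian. By \eqref{var}, the logarithms of the kernels at time $-1$ are then uniformly bounded in $L^2$ of the kernel measures. Hence the tails are negligible and the entropies converge to $0$.

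(3) By (2) and \eqref{lip}, $\N_{x,t_2}(\theta^2r^2)\ge-\epsilon-\sqrt{n/2}\,\delta/\theta$. Choose $\delta\le\theta^2$ so small that this is at least $-2\epsilon$, and apply (1).
\end{proof}

\subsection{Noncollapsed solitons in dimension four}

In the next two statements, all solitons are four-dimensional, nonflat, $\kappa$-noncollapsed for a fixed $\kappa$, and normalized by \eqref{norm}. We use repeatedly that a Ricci-flat four-manifold with a nonzero parallel vector field is flat.

\begin{Lemma}\label{small}
If $x_i\in(M_i,g_i,f_i)$ and $R(x_i)\to0$, then $\rho(x_i)\to\infty$.
\end{Lemma}

\begin{proof}
Suppose that $\rho_i=\rho(x_i)\to\rho_\infty<\infty$. Normalize $f_i(x_i)=0$, and put $g_i'=\rho_i^{-2}g_i$ and $b_i=f_i/\rho_i$. Then $|\nabla b_i|^2_{g_i'}=1-R_{g_i}\le1$. As in \cite{Zh10,HM15}, we make the conformal change $\tilde g_i=e^{f_i}g_i'$. By \eqref{norm},
\[
\Ric(\tilde g_i)=\tfrac12\rho_i^2\,(db_i\otimes db_i-g_i'),\qquad\Delta_{\tilde g_i}b_i=\rho_ie^{-f_i}.
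\]
On $g_i'$-balls of fixed radius about $x_i$, the metrics $\tilde g_i$ are thus uniformly equivalent to $g_i'$ and have bounded Ricci curvature. They are noncollapsed there, by volume comparison and the bound $|B_{g_i'}(x_i,1)|\ge\kappa$.

For four-manifolds with these two properties, the curvature is locally bounded in $L^2$ \cite{CN15}, and a subsequence converges to an orbifold \cite{An89,An90}. The convergence is $C^{1,\alpha}$ away from isolated singular points. At those points the tangent cone is $\R^4/\Gamma$, with $\Gamma\ne\{1\}$ acting freely on $S^3$. By elliptic regularity for the displayed system, $(g_i',b_i)$ converges smoothly to some $(g',b)$ on the connected regular part. The limit $x_\infty$ of $x_i$ is regular, since $|\Rm_{g_i'}|\le1$ on the unit ball about $x_i$.

In the limit,
\[
\Ric=\rho_\infty\nabla^2b,\qquad(\Delta+\rho_\infty\nabla_{\nabla b})|\nabla b|^2=2|\nabla^2b|^2,\qquad|\nabla b|\le1=|\nabla b|(x_\infty).
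\]
By the strong maximum principle, $\nabla b$ is a parallel unit field. So $g'$ is Ricci-flat, and hence flat. No $\Gamma$ as above fixes a unit vector, so there are no singular points. Therefore $\rho_i^2|\Rm|\to0$ on $B_{g_i}(x_i,D\rho_i)$ for every $D$. As $|\nabla f_i|\le1$ and $\rho_i$ is bounded, this gives $\rho(x_i)\ge2\rho_i$ for large $i$, which is absurd.
\end{proof}

\begin{Proposition}\label{key}
There is $c(\kappa)>0$ such that $R\,(1+\rho)^2\ge c(\kappa)$ at every point.
\end{Proposition}

\begin{proof}
\emph{Step 1: choice of scale.} Let $\gamma(\Lambda)$ be the infimum of $R(1+\rho)^2$ over all our solitons and all points with $\rho\le\Lambda$. It is positive by Lemma \ref{small}. Suppose that $\gamma(\Lambda)\to0$ as $\Lambda\to\infty$. Choose points $x_i$ with $\rho_i=\rho(x_i)\le i$ and $R(x_i)(1+\rho_i)^2\le2\gamma(i)$. Then $\rho_i\to\infty$, again by Lemma \ref{small}.

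Let $g_i(t)$ be the canonical forms, parabolically rescaled so that $\rho(x_i,0)=1$. From now on all quantities refer to $g_i(t)$. We have $R(x_i,0)\to0$. The functions $U_i=R/R(x_i,0)$ satisfy
\begin{equation}\label{U}
(\partial_t-\Delta)U_i\ge0,\qquad U_i(x_i,0)=1,\qquad U_i+1\ge\tfrac12(\rho+\rho_i^{-1})^{-2}.
\end{equation}
The last inequality follows from the choice of $x_i$ where $\rho\le1$, and it is trivial elsewhere.

Let $X_i$ be $\rho_i$ times the original field $\nabla f_i$, and let $\Psi_s$ be its flow. Then
\begin{equation}\label{X}
|X_i|^2=1-\rho_i^{-2}R,\qquad\nabla X_i=\rho_i^{-1}\Ric,\qquad\Psi_s^*g_i(t)=g_i(t-s/\rho_i).
\end{equation}
So every smooth local limit carries a parallel unit field. A local limit whose scalar curvature vanishes at a point is Ricci-flat at earlier times, by the strong maximum principle, and hence flat. This proves the following statement.
\begin{itemize}
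\item[$(*)$] If $\rho(p_i,t_i)\ge r>0$ and $R(p_i,t_i)\to0$, then $\Rm$ and all its derivatives tend to $0$ uniformly on $B_{g_i(t_i)}(p_i,r/2)\times[t_i-r^2/2,t_i]$.
\end{itemize}

\emph{Step 2: a maximal flat cylinder.} Identify $X_i^\perp\subset T_{x_i}M_i$ with $\R^3$, and let $D_a\subset\R^3$ be the open ball of radius $a$. Using the exponential map of $g_i(0)$, define
\[
E_i(z,s)=\Psi_s(\exp_{x_i}z),\qquad E_i(z)=E_i(z,0).
\]
Let $a\in[1,\infty]$ be the supremum of those $a'$ for which $\rho(\cdot,0)$ is bounded below on $E_i(\overline D_{a'})$ by a positive constant, for all large $i$.

Fix $a'<a$, and let $r>0$ be such a constant. We claim that $|\Rm|\to0$ uniformly on $E_i(\overline D_{a'})\times[-T,0]$ for every $T$. For $T=0$, apply $(*)$ a bounded number of times along each radial geodesic. If the claim holds for $T$, then Lemma \ref{reg}(3) gives $\rho\ge\delta r$ on that set. So $(*)$ proves the claim for $T+\delta^2r^2/2$, and it holds for all $T$ by induction.

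By $(*)$, the derivatives of the curvature tend to $0$ as well. By Lemma \ref{reg}(1) and (2), the curvature near $E_i(\overline D_{a'})$ stays bounded for a definite time after $0$. Shi's estimates then extend the convergence to times $t\le O(1/\rho_i)$. The Jacobi equation along radial geodesics, together with \eqref{X}, now shows that
\begin{equation}\label{euc}
E_i^*g_i(t)\to|dz|^2+ds^2\quad\text{smoothly on compact subsets of }D_a\times\R\times(-\infty,0].
\end{equation}
If $a=\infty$, this gives $\rho(x_i,0)\ge2$ for large $i$, which is false. So $a<\infty$.

After passing to a subsequence, there are $y_i\to y\in\partial D_a$ with $\rho(E_i(y_i),0)\to0$. For $z\in D_a$, join $E_i(z)$ to $E_i(y_i)$ through $E_i((1-\eta)y_i)$, and let $\eta\to0$. Since $\rho$ is $1$-Lipschitz, we get $\rho(E_i(z),0)\le|z-y|+o(1)$. Now apply Lemma \ref{reg}(3) from time $t-s/\rho_i$ to time $0$:
\[
\rho(E_i(z,s),t)=\rho(E_i(z),t-s/\rho_i)\le\delta^{-1}|z-y|+o(1).
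\]
Put $c_0=\delta^2/4$. By \eqref{U}, on any compact subset of $D_a\times\R\times(-\infty,0]$ and for large $i$,
\begin{equation}\label{Ulow}
U_i(E_i(z,s),t)+1\ge c_0|z-y|^{-2}.
\end{equation}

\emph{Step 3: comparison.} For $a'<a$, let $\varphi>0$ solve $\Delta\varphi=3\varphi$ in $D_{a'}$, with boundary values $c_0|z-y|^{-2}$. Since $\frac14+\frac{\pi^2}4<3$, the function
\[
W=e^{t/4}\cos(\pi s/2)\,\varphi(z)
\]
is a subsolution of the Euclidean heat equation on $\overline D_{a'}\times[-1,1]\times[-T,0]$. Choose $T$ so large that $W\le1$ at $t=-T$. By \eqref{Ulow}, $W\le U_i\circ E_i+1$ on the parabolic boundary. By \eqref{euc}, $(\partial_t-\Delta_{E_i^*g_i(t)})W\le o(1)$. The maximum principle and \eqref{U} therefore give $\varphi(0)\le2$.

On the other hand, the mean value formula for $\Delta\varphi=3\varphi$ in $\R^3$ gives
\[
\varphi(0)=\frac{\sqrt3\,a'}{\sinh(\sqrt3\,a')}\cdot\frac{c_0}{2aa'}\log\frac{a+a'}{a-a'} .
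\]
This tends to $\infty$ as $a'\to a$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
(1) If $\mu_\infty>-\infty$, then Lemma \ref{logsob} and Perelman's no local collapsing argument \cite[\S4]{Per02} show that the soliton is $\kappa$-noncollapsed.

For the converse we may assume $n=4$. Indeed, taking the product with $\R$ preserves the Nash entropy and changes $\kappa$ by a dimensional factor. A flat noncollapsed soliton is $\R^4$, where $\mu_\infty=0$. So we may also assume that the soliton is not flat.

By Lemma \ref{entropy}, $\int R\,d\nu_{o,t}\le2/t$. Hence the set $\Omega=\{R\le4/t\}$ has $\nu_{o,t}(\Omega)\ge\frac12$. For large $t$ and $x\in\Omega$, Proposition \ref{key} gives $\rho(x)\ge c\sqrt t$ with $c=c(\kappa)$. Thus $|B_{c\sqrt t}(x)|\ge\kappa c^4t^2$, and Lemma \ref{upper} yields $\N_x(t)\ge-Y_0(\kappa)$ on $\Omega$.

By Lemma \ref{basepoint} and \eqref{grad}, the function $x\mapsto\N_x(t)$ has $\nu_{o,t}$-variance at most $4$. Its mean is therefore at least $-Y_0-\sqrt8$. The semigroup property and the concavity of entropy give $H_o(2t)\ge\int H_x(t)\,d\nu_{o,t}(x)$. Hence
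\[
\N_o(2t)\ge-Y_0-\sqrt8-2\log2 .
\]
Letting $t\to\infty$ bounds $\mu_\infty$ from below. The volume estimate then follows from Theorem \ref{main}.

(2) The examples are elementary. Let $N$ be a Ricci-flat K3 surface, and let $T^k$ be a flat torus. Take $M=N\times T^{n-5}\times\R$, with $f$ the last coordinate. For $n\ge6$, we may instead take the product of $N\times T^{n-6}$ with the normalized cigar soliton.

Every ball of radius larger than $\operatorname{diam}N$ contains a point where $|\Rm|\ge\max_N|\Rm|>0$. The noncollapsing condition therefore concerns only bounded radii, where it holds because $M$ has bounded geometry. The volume growth is linear, so $\mu_\infty=-\infty$ by Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{CMZ21b}

\bibitem[An89]{An89} M.~T. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. \textbf{2} (1989).

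\bibitem[An90]{An90} M.~T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102} (1990).

\bibitem[Ap17]{Ap17} A. Appleton, \emph{A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, arXiv:1708.00161.

\bibitem[Bam20a]{Bam20a} R.~H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Bam20c]{Bam20c} R.~H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[BCMZ21]{BCMZ} R.~H. Bamler, P.-Y. Chan, Z. Ma, Y. Zhang, \emph{An optimal volume growth estimate for noncollapsed steady gradient Ricci solitons}, arXiv:2110.04661.

\bibitem[BGL14]{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem[Ch09]{Ch09} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

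\bibitem[CLY12]{CLY12} B. Chow, P. Lu, B. Yang, \emph{A necessary and sufficient condition for Ricci shrinkers to have positive AVR}, Proc. Amer. Math. Soc. \textbf{140} (2012).

\bibitem[CMZ21b]{CMZ21b} P.-Y. Chan, Z. Ma, Y. Zhang, \emph{A uniform Sobolev inequality for ancient Ricci flows with bounded Nash entropy}, arXiv:2107.01419.

\bibitem[CMZ22]{CMZ22} P.-Y. Chan, Z. Ma, Y. Zhang, \emph{Volume growth estimates of gradient Ricci solitons}, arXiv:2202.13302.

\bibitem[CN15]{CN15} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem[CZ10]{CZ10} H.-D. Cao, D. Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differential Geom. \textbf{85} (2010).

\bibitem[DW26]{DW26} Y. Deng, G. Wang, \emph{Classification of cohomogeneity one steady gradient Ricci solitons in dimension four and five}, arXiv:2611.08206.

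\bibitem[HM15]{HM15} R. Haslhofer, R. M\"uller, \emph{A note on the compactness theorem for 4d Ricci shrinkers}, Proc. Amer. Math. Soc. \textbf{143} (2015).

\bibitem[HN14]{HN14} H.-J. Hein, A. Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. \textbf{67} (2014).

\bibitem[HS26]{HS26} A.~G. Hebbar, N. \v{S}e\v{s}um, \emph{Asymptotic geometry of four-dimensional steady solitons}, arXiv:2603.21397.

\bibitem[JLZ16]{JLZ16} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. \textbf{44} (2016).

\bibitem[Lai20]{Lai20} Y. Lai, \emph{A family of 3d steady gradient solitons that are flying wings}, arXiv:2010.07272.

\bibitem[LW20]{LW20} Y. Li, B. Wang, \emph{Heat kernel on Ricci shrinkers}, Calc. Var. Partial Differential Equations \textbf{59} (2020).

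\bibitem[MS13]{MS13} O. Munteanu, N. \v{S}e\v{s}um, \emph{On gradient Ricci solitons}, J. Geom. Anal. \textbf{23} (2013).

\bibitem[MW12]{MW12} O. Munteanu, J. Wang, \emph{Analysis of weighted Laplacian and applications to Ricci solitons}, Comm. Anal. Geom. \textbf{20} (2012).

\bibitem[MZ21]{MZ21} Z. Ma, Y. Zhang, \emph{Perelman's entropy on ancient Ricci flows}, arXiv:2101.01233.

\bibitem[Ni04]{Ni04} L. Ni, \emph{Addenda to ``The entropy formula for linear heat equation''}, J. Geom. Anal. \textbf{14} (2004).

\bibitem[Per02]{Per02} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Vi00]{Vi00} C. Villani, \emph{A short proof of the ``concavity of entropy power''}, IEEE Trans. Inform. Theory \textbf{46} (2000).

\bibitem[Wa97]{Wa97} F.-Y. Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields \textbf{109} (1997).

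\bibitem[WW13]{WW13} G. Wei, P. Wu, \emph{On volume growth of gradient steady Ricci solitons}, Pacific J. Math. \textbf{265} (2013).

\bibitem[WW23]{WW23} J. Wang, Y. Wang, \emph{Rigidity and $\varepsilon$-regularity theorems of Ricci shrinkers}, arXiv:2308.06560.

\bibitem[WW26]{WW26} B. Wang, J. Wang, \emph{Heat kernel on Ricci shrinker metric measure spaces}, arXiv:2609.18594.

\bibitem[Xi26]{Xi26} Y. Xiao, \emph{Scalar curvature estimates for noncollapsed gradient steady Ricci solitons with $O(n-1)$-symmetry}, arXiv:2612.05909.

\bibitem[Zh10]{Zh10} Z. Zhang, \emph{Degeneration of shrinking Ricci solitons}, Int. Math. Res. Not. (2010).

\end{thebibliography}

\end{document}
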